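\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\B}{\mathbb B}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The thin obstacle problem with measurable coefficients]{The thin obstacle problem for degenerate elliptic operators with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a three-ball inequality and strong unique continuation for solutions to the thin obstacle problem associated with $(-\dv(b(x)\nabla))^s$, $0<s<1$, with zero obstacle. The coefficients are only bounded and measurable, a class in which the underlying equation has neither property. We deduce that the whole free boundary has dimension at most $n-\delta$, where $\delta>0$ depends only on $n$, $s$ and the ellipticity. Fractal examples show that the dimension can be arbitrarily close to $n$, whereas for VMO coefficients it is at most $n-1$. The estimates for measurable coefficients also hold in every Carnot group.
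\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}\label{S:intro}

In this paper we estimate the size of the whole free boundary, with no regularity assumption on the coefficients, in the problem
\begin{equation}\label{P}
\begin{cases}
\dv(y^aA(x)\nabla U)=0&\text{in }\B_1^+,\\
\min\{U(x,0)-\psi(x),-\p_y^aU(x,0)\}=0&\text{on }B_1.
\end{cases}
\end{equation}
Here $\B_1^+$ is the upper half of the unit ball in the space of the variables $X=(x,y)\in\R^n\times\R$, $B_1$ is its flat face, $-1<a<1$, and $\p_y^aU(x,0)=\lim_{y\to0^+}y^aU_y(x,y)$. The matrix has the form
\begin{equation}\label{type}
A(x)=\begin{pmatrix}b(x)&0\\0&1\end{pmatrix},\qquad
\lambda|\xi|^2\le\langle b(x)\xi,\xi\rangle\le\lambda^{-1}|\xi|^2,
\end{equation}
where $b$ is symmetric and \emph{merely measurable}. A constant is called \emph{universal} if it depends only on $n$, $a$ and $\lambda$. We write
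\[
s=\frac{1-a}2,\qquad L=-\dv_x(b\nabla_x),\qquad u=U(\cdot,0),\qquad \mu=-\p_y^aU(\cdot,0).
\]
The free boundary $\Gamma(U)$ is the relative boundary of $\{u=\psi\}$ in $B_1$.

Our first result is a De Giorgi type theorem for the weighted normal derivative.

\begin{theorem}\label{T:holder}
Let $U$ solve \eqref{P}, with $\psi\in W^{1,2}(B_1)$ and $\psi,L\psi\in L^\infty(B_1)$. There exist universal $\alpha,C>0$ such that
\[
\|U\|_{C^\alpha(\overline{\B_{1/2}^+})}+\|y^aU_y\|_{C^\alpha(\overline{\B_{1/2}^+})}
\le C\big(\|U\|_{L^2(\B_1^+,y^a)}+\|\psi\|_{L^\infty}+\|L\psi\|_{L^\infty}\big).
\]
\end{theorem}

Nothing more can be expected. If $w>0$ and $Lw=0$, then $U=-y^{2s}w(x)$ is a solution with $\psi=0$ and $\mu=2sw$.

To study the free boundary one has to restrict the obstacle, since $U\equiv0$ solves \eqref{P} for every smooth $\psi\le0$. We take $\psi=0$, and return to other obstacles in Corollary \ref{C:nonlocal}. By Theorem \ref{T:holder} the free boundary is then contained in the \emph{extended free boundary}
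\[
\Gamma^\star(U)=\{x\in B_1\mid u(x)=\mu(x)=0\}.
\]
We call $U$ \emph{nontrivial} if $\Gamma^\star(U)\ne B_1$, and we set $M(x,r)=\sup_{\B_r^+(x)}|U|$ for $x$ in the thin space. Our second result takes the place of Almgren's monotonicity formula.

\begin{theorem}\label{T:three}
There is a universal $C_0\ge2$ with the following property. If $U$ is a bounded solution to \eqref{P} with $\psi=0$, then for all $x\in B_1$, all $0<r\le\rho\le R\le1-|x|$ and all integers $j\ge1$,
\begin{equation}\label{three}
M(x,\rho)\le C_0^j\left[\Big(\frac\rho r\Big)^{2j+2}M(x,r)+\Big(\frac\rho R\Big)^{2j}M(x,R)\right].
\end{equation}
In particular, a nontrivial solution vanishes to finite order at every point of $B_1$.
\end{theorem}

We stress that this is false for the equation alone. For $n\ge3$, Miller \cite{Mi} constructed a H\"older continuous $b$ and a solution $w\not\equiv0$ of $Lw=0$ which vanishes in a half-space. The function $U=w(x)$ satisfies all the conditions in \eqref{P} except $u\ge0$. It is thus the unilateral constraint that produces unique continuation.

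The following is our main result.

\begin{theorem}\label{T:main}
There exist universal $\delta,C>0$ such that every bounded nontrivial solution to \eqref{P} with $\psi=0$ satisfies, for $0<r<1$,
\begin{equation}\label{mink}
\big|\{x\in\R^n\mid \operatorname{dist}(x,\Gamma^\star(U)\cap B_{1/2})<r\}\big|\le C\mathcal N r^\delta,
\end{equation}
where
\[
\mathcal N=\log_2\Big(2+\frac{\sup_{\B_1^+}|U|}{\sup_{B_{1/2}}(u+\mu)}\Big)<\infty.
\]
In particular, the free boundary has Hausdorff dimension at most $n-\delta$.
\end{theorem}

The next theorem shows that $\delta$ must degenerate with the ellipticity, and that the classical dimension is recovered as soon as the mean oscillation of $b$ vanishes at small scales.

\begin{theorem}\label{T:sharp}
Let $-1<a<1$ and $\psi=0$.
\begin{itemize}
\item[(i)] If $b\in\mathrm{VMO}$, in particular if $b$ is continuous, and $U$ is as in Theorem \ref{T:main}, then $\Gamma^\star(U)\cap B_{1/2}$ has upper Minkowski dimension at most $n-1$.
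\item[(ii)] For every $n\ge2$ and $d<n$ there exist $\lambda>0$, a measurable matrix as in \eqref{type}, and a solution to \eqref{P} whose free boundary has Hausdorff dimension larger than $d$.
\end{itemize}
\end{theorem}

We now discuss earlier work. For $A=\mathbb I$ the regular part of the free boundary was described in \cite{ACS,CSS}, and Focardi and Spadaro \cite{FS} proved that the whole free boundary has locally finite $(n-1)$-dimensional Minkowski content. For $a=0$, the optimal regularity of solutions and the regular set were treated in \cite{GG,GPG} for Lipschitz coefficients, in \cite{KRS1,KRS2} for $W^{1,p}$ coefficients with $p>n+1$, and in \cite{RS,JPS} for H\"older coefficients. Still for $a=0$, Andreucci, Focardi and Spadaro \cite{AFS} extended the theorem of \cite{FS} to Lipschitz coefficients, and studied the points of finite order of contact for $W^{1,p}$ coefficients. These works allow the matrix to depend on $y$.

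For $a\neq0$, the problem \eqref{P}--\eqref{type} was studied by Banerjee, Buseghin and Garofalo \cite{BBG}, whose paper is our starting point. They obtained the optimal regularity and the $C^{1,\gamma}$ smoothness of the regular set for Lipschitz $b$ and $a\ge0$. The restriction on $a$ enters their work through the H\"older estimate for $y^aU_y$, which Theorem \ref{T:holder} provides in the full range.

The above results on the whole free boundary rest on frequency formulas, and so require derivatives of the coefficients. For measurable coefficients it was, to our knowledge, not known whether the free boundary has zero Lebesgue measure. In the classical obstacle problem one has matching quadratic bounds from above and below even for such coefficients, see \cite{BH}. Here there is no analogous nondegeneracy, since solutions can vanish to arbitrarily high order.

Our proofs use no Rellich identity and no commutation of derivatives. For this reason they also apply to subelliptic operators, where the lack of a general frequency formula is an obstruction already for $b=\mathbb I$.

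\begin{theorem}\label{T:carnot}
Theorems \ref{T:holder}, \ref{T:three} and \ref{T:main} remain valid when $\R^n$ is replaced by a Carnot group $\G$, $\nabla_x$ by its horizontal gradient, the distance by the Carnot--Carath\'eodory distance, and $n$ by the homogeneous dimension $Q$. The constants then depend on $\G$, $a$ and $\lambda$.
\end{theorem}

By the extension theorem in \cite{ST,CSt}, these results translate to the nonlocal obstacle problem. We call $\psi$ \emph{$L$-analytic} in an open set $\Omega$ if all the functions $L^k\psi$, $k\ge0$, belong to $W^{1,2}_{loc}(\Omega)$ and, on each compact subset, $|L^k\psi|\le C^{k+1}(2k)!$ for some $C$. For instance, this is the case if $L\psi$ is constant or $\psi$ is an eigenfunction of $L$.

\begin{corollary}\label{C:nonlocal}
Let $0<s<1$, let $\psi$ be $L$-analytic in $\Omega\subset\R^n$, and let $v\in D(L^{s/2})$ be a variational solution of $\min\{L^sv,v-\psi\}=0$ in $\Omega$. Then $v$ and $L^sv$ are locally H\"older continuous in $\Omega$. The set $\Omega\cap\p\{v>\psi\}$ has Hausdorff dimension at most $n-\delta$, and at most $n-1$ if $b\in\mathrm{VMO}$.
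\end{corollary}

The idea behind Theorem \ref{T:three} is to test the equation against singular solutions of arbitrarily high order whose Cauchy data on the thin space have a sign. For constant coefficients, arguments of this kind appear in the local Hopf lemma of Baouendi and Rothschild \cite{BR}, and in the proof by Franceschini and Savin \cite{FrS} that homogeneous solutions have no degree in $(2k,2k+1)$; see \cite{CC} for $a\ne0$. We construct such singular solutions from the heat kernel of $L$. All derivatives fall on an explicit one-dimensional kernel, so that only Gaussian bounds are needed.

The paper is organised as follows. Section \ref{S:prelim} fixes the setting and recalls the linear theory. In Section \ref{S:holder} we prove Theorem \ref{T:holder}. Section \ref{S:three} contains the construction just described, a stability estimate for the Cauchy problem, and the proof of Theorem \ref{T:three}. In Section \ref{S:dim} we prove Theorem \ref{T:main}, Theorem \ref{T:sharp}(i) and Corollary \ref{C:nonlocal}. The example in Theorem \ref{T:sharp}(ii) is built in Section \ref{S:example}. For a broader account of thin obstacle problems we refer to \cite{PSU,FR}.

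\section{Preliminaries}\label{S:prelim}

We prove Theorems \ref{T:holder}--\ref{T:main} directly in a Carnot group $\G$, which establishes Theorem \ref{T:carnot} as well. The reader interested only in the Euclidean case should take $\G=\R^n$ and $Q=n$ throughout.

We denote by $\nabla_x$ and $\dv_x$ the horizontal gradient and divergence, and we set $\nabla=(\nabla_x,\p_y)$. The distance $d$ is geodesic, its balls satisfy $|B_r(x)|=cr^Q$, and the function $|x|=d(x,0)$ satisfies $|\nabla_x|x||\le1$. The thick balls $\B_r(X)\subset\G\times\R$ refer to the distance $(d(x,x')^2+|y-y'|^2)^{1/2}$, and we identify $x$ with $(x,0)$. We may assume that $b$ is defined in all of $\G$. The class \eqref{type} is preserved by left translations and dilations, and we use this freely. The letters $c,C$ stand for positive universal constants.

We put $L_a=\dv(|y|^aA\nabla)$. Functions on a half-ball are extended evenly in $y$ unless we say otherwise, and local Sobolev regularity in a half-ball is always meant up to the flat face. Since $|y|^{-a}$ is locally integrable, integration along vertical segments shows that functions in $W^{1,2}_{loc}(|y|^a)$ have traces in $L^2_{loc}$. The traces of $U,V,W$ are denoted by $u,v,w$.

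A solution to \eqref{P} is a function $U\in W^{1,2}(\B_1^+,y^a)$, with $u\ge\psi$, such that $\int\langle A\nabla U,\nabla\vf\rangle y^a\ge0$ for all $\vf\in W^{1,2}(\B_1^+,y^a)$ which have compact support in $\B_1^+\cup B_1$ and satisfy $u+\vf\ge\psi$ on $B_1$. Given a bounded $f=f(x)$, we also consider the inequality
\begin{equation}\label{VI}
\int_{\B_1^+}\big(\langle A\nabla U,\nabla\vf\rangle+f\vf\big)y^a\ge0
\end{equation}
for compactly supported $\vf$, in three situations:
\begin{itemize}
\item[(S)] $u\ge0$, and \eqref{VI} holds whenever $u+\vf\ge0$ on $B_1$;
\item[(D)] $u=0$, and \eqref{VI} holds whenever $\vf=0$ on $B_1$;
\item[(N)] \eqref{VI} holds for every $\vf$.
\end{itemize}
These are the Signorini, Dirichlet and Neumann problems for $L_aU=y^af$. When $f=0$, the odd extension of a solution of (D), and the even extension of a solution of (N), solve $L_aU=0$ in $\B_1$.

The weights $|y|^{\pm a}$ are in the class $A_2$. We therefore have the following facts for both $a$ and $-a$, see \cite{FKS} for $\R^n$ and \cite{Lu} for Carnot groups. The weighted Poincar\'e inequality holds on balls. A nonnegative subsolution $V$ of $L_a$ in $\B_r(X)$ satisfies, for $0<\tau<1$,
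\begin{equation}\label{sub}
\int_{\B_{\tau r}}|\nabla V|^2|y|^a\le\frac C{(1-\tau)^2r^2}\int_{\B_r}V^2|y|^a,\qquad
\sup_{\B_{\tau r}}V^2\le C_\tau\frac{\int_{\B_r}V^2|y|^a}{\int_{\B_r}|y|^a}.
\end{equation}
A solution $V$ satisfies \eqref{sub} and, for a universal $\alpha_0>0$,
\begin{equation}\label{osc}
\osc_{\B_\rho}V\le C(\rho/r)^{\alpha_0}\sup_{\B_r}|V|,\qquad0<\rho\le r.
\end{equation}
The corresponding interior $C^{\alpha_0}$ estimate holds for the equation $Lv=g$ in the thin space, with $g$ bounded.

The operator $L$ is self-adjoint and nonnegative on $L^2(\G)$, and $e^{-tL}$ preserves positivity. Its heat kernel $p(x,t)$ with pole at the origin satisfies
\begin{equation}\label{gauss}
C^{-1}t^{-Q/2}e^{-C|x|^2/t}\le p(x,t)\le Ct^{-Q/2}e^{-|x|^2/(Ct)},
\end{equation}
see \cite{Ar} for $\R^n$ and \cite{SCS} for Carnot groups.

We shall twice reduce an estimate to the case of smooth coefficients, as follows. Let $b_k\to b$ a.e. be mollifications of $b$; they satisfy \eqref{type} with the same $\lambda$. If $U\in W^{1,2}(\B_1^+,y^a)$ solves (S) or (N), let $U_k$ solve the same problem for $A_k$, with the boundary values of $U$ on the curved part of $\p\B_1^+$. Adding the two variational inequalities gives
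\begin{equation}\label{approx}
\|\nabla(U_k-U)\|_{L^2(y^a)}\le C\|(A_k-A)\nabla U\|_{L^2(y^a)}\longrightarrow0.
\end{equation}

We close this section with a version of Moser's growth lemma for the thin space.

\begin{lemma}\label{L:growth}
For every $\ve\in(0,1]$ there is $\theta_\ve<1$, depending only on $\ve$ and universal constants, with the following property. If $V\ge0$ is a subsolution of $L_a$ or of $L_{-a}$ in $\B_{4r}$, and $|\{v=0\}\cap B_{2r}|\ge\ve|B_{2r}|$, then $\sup_{\B_r}V\le\theta_\ve\sup_{\B_{4r}}V$.
\end{lemma}

\begin{proof}
We treat $L_a$, and assume $r=1$ and $\sup_{\B_4}V=1$. For $t>0$ the function $H=\log^+\frac1{1+t-V}$ is a subsolution. Testing the inequality for $V$ with $\zeta^2/(1+t-V)$, where $\zeta$ is a cutoff, we find $\int_{\B_3}|\nabla H|^2|y|^a\le C$. Let $\bar H$ be the weighted mean of $H$ on $\B_3$. By the Poincar\'e and trace inequalities, $H-\bar H$ is universally bounded in $L^2(\B_3,|y|^a)$ and in $L^2(B_2)$. The trace of $H$ vanishes on $\{v=0\}$, so $\bar H\le C\ve^{-1/2}$. Now \eqref{sub} gives $H\le C\ve^{-1/2}$ in $\B_1$, and we let $t\to0$.
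\end{proof}

\section{The conjugate equation and H\"older regularity of $U$, $y^aU_y$}\label{S:holder}

We begin with a $W^{2,2}$ type result. It is used only qualitatively, so we may assume that $b$ is smooth. In the spirit of \cite{BS}, we replace difference quotients by a regularisation which preserves the constraint.

\begin{lemma}\label{L:conj}
Let $b$ be smooth, let $U$ solve {\rm(S)}, {\rm(D)} or {\rm(N)}, and set $Z=-y^aU_y$. Then $Z\in W^{1,2}_{loc}(y^{-a})$ and $Z_y=-y^a(LU+f)$. The trace $\mu$ of $Z$ satisfies
\begin{equation}\label{weak}
\int_{\B_1^+}\big(\langle A\nabla U,\nabla\vf\rangle+f\vf\big)y^a=\int_{B_1}\mu\vf
\end{equation}
for every compactly supported $\vf\in W^{1,2}(y^a)$. Furthermore,
\begin{equation}\label{conj}
\int_{\B_1^+}\langle A\nabla Z,\nabla\eta\rangle y^{-a}\le\int_{B_1}f\eta
\end{equation}
for every compactly supported $\eta\in W^{1,2}(y^{-a})$ whose trace satisfies $\eta\ge0$ and $u\eta=0$ in case {\rm(S)}, is arbitrary in case {\rm(D)}, and vanishes in case {\rm(N)}.
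\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be a smooth cutoff which equals one near a given compact subset of $\B_1^+\cup B_1$ and is independent of $y$ for small $y$. Set
\[
V=\chi U,\qquad g=\chi f+2\langle A\nabla\chi,\nabla U\rangle+Uy^{-a}L_a\chi\in L^2(y^a).
\]
For $\vf\in W^{1,2}(\{y>0\},y^a)$ we have
\[
\int\big(\langle A\nabla V,\nabla\vf\rangle+g\vf\big)y^a=\int\big(\langle A\nabla U,\nabla(\chi\vf)\rangle+f\chi\vf\big)y^a.
\]
Let $T_t=t^{-1}(1-e^{-tL})$, acting in the variable $x$, and take $\vf=-tT_tV$. The trace of $U+\chi\vf$ is $(1-\chi^2)u+\chi e^{-tL}v$, so $\chi\vf$ is admissible in \eqref{VI} in all three cases. Since $0\le T_t\le L$, the spectral theorem yields, with norms in $L^2(y^a)$,
\[
\|T_tV\|^2+\|T_t^{1/2}V_y\|^2\le\int\langle A\nabla V,\nabla T_tV\rangle y^a\le\|g\|\,\|T_tV\|.
\]
Letting $t\to0$ we obtain $LV,\nabla_xV_y\in L^2(y^a)$. The equation gives $Z_y=-y^a(LU+f)$, hence $Z\in W^{1,2}_{loc}(y^{-a})$, and an integration by parts gives \eqref{weak}.

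Now let $\chi=1$ near the support of $\eta$, and denote by $(\cdot,\cdot)$ the product of $L^2(\G)$. By dominated convergence,
\begin{align*}
\int\langle A\nabla Z,\nabla\eta\rangle y^{-a}-\int_{B_1}f\eta
&=-\int_0^\infty\big[(L^{1/2}V_y,L^{1/2}\eta)+(LV,\eta_y)\big]dy\\
&=-\lim_{t\to0}\int_0^\infty\frac d{dy}(T_tV,\eta)\,dy=\lim_{t\to0}\big(T_tv,\eta(\cdot,0)\big).
\end{align*}
The last product is zero in cases (D) and (N). In case (S) it equals $-t^{-1}(e^{-tL}v,\eta(\cdot,0))\le0$.
\end{proof}

We record two consequences. If $f=0$, the map $U\mapsto Z$ sends solutions of (N) for $L_a$ to solutions of (D) for $L_{-a}$, and solutions of (D) for $L_a$ to solutions of (N) for $L_{-a}$. In case (S), taking $\vf\ge0$, and then $\vf=\pm\zeta U$ with $\zeta$ a cutoff, we find $\mu\ge0$ and $u\mu=0$.

The classical proofs of $C^{1,\alpha}$ regularity \cite{Ki,Ur}, adapted to the weighted case in \cite{BBG}, show that at each scale either the normal or the tangential derivatives decay. With measurable coefficients the tangential derivatives may be unbounded. In the second alternative we shall use instead the quantity $r^{-2s}\sup_{\B_r}U^+$.

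\begin{proof}[Proof of Theorem \ref{T:holder}]
The function $\psi$ is locally H\"older continuous. We replace $U$ by $U-\psi-\frac{\|L\psi\|_\infty}{2(1+a)}y^2$ and divide by a constant. We may thus assume that $U$ solves (S) with $-1\le f\le0$ and $\|U\|_{L^2(y^a)}\le1$. By \eqref{approx} it suffices to prove a universal estimate when $b$ is smooth.

\medskip\noindent\emph{Step 1: Subsolutions.} Let $\vf\ge0$ be a test function. Use $\vf\min\{U^\pm/t,1\}$ in \eqref{weak} and $\pm\vf\min\{Z^\pm/t,1\}$ in \eqref{conj}, and let $t\to0$. Since $u,\mu\ge0$ and $u\mu=0$, we find that
\[
U^-\quad\text{and}\quad W=U^++\frac{y^2}{2(1+a)}
\]
are subsolutions of $L_a$ in $\B_1$, and that $Z^+$ and $Z^-$ are subsolutions of $L_{-a}$. Noting that $Z^2y^{-a}=U_y^2y^a$, we obtain from \eqref{sub}
\begin{equation}\label{bounded}
|U|+|Z|\le C\quad\text{in }\B_{7/8}.
\end{equation}
We shall also use the identity
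\begin{equation}\label{vertical}
U(x,y)=u(x)-\int_0^yt^{-a}Z(x,t)\,dt.
\end{equation}

\medskip\noindent\emph{Step 2: An alternative.} We claim that there is a universal $\beta\in(0,1+a]$ such that, for each $x_0\in B_{3/4}$ and each $r\le1/8$,
\begin{equation}\label{alt}
\text{either}\quad\sup_{\B_r(x_0)}|Z|\le Cr^\beta,\qquad\text{or}\quad\sup_{B_r(x_0)}u\le Cr^{2s+\beta}.
\end{equation}
We omit the centre $x_0$, and set $r_i=4^{-i}/8$ and $P_i=r_i^{-2s}\sup_{\B_{r_i}}W$. Clearly $P_{i+1}\le16P_i$. Since $Z^-$ has zero trace, Lemma \ref{L:growth} gives $\sup_{\B_{r_i}}Z^-\le C\theta^i$ for a universal $\theta<1$, which we take larger than $4^{-1-a}$.

Let $\ve>0$ be a small universal constant. We say that $i$ is of the first kind if $|\{u>0\}\cap B_{2r_{i+1}}|\ge\ve|B_{2r_{i+1}}|$. Since $\mu=0$ on $\{u>0\}$, for such $i$ we have
\begin{equation}\label{first}
\sup_{\B_{r_{i+1}}}Z^+\le\theta_\ve\sup_{\B_{r_i}}Z^+.
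\end{equation}
Suppose that $i$ is not of the first kind. If $x\in B_{r_{i+1}}$ and $(2\ve)^{1/Q}r_{i+1}\le\rho\le r_{i+1}/2$, then $w=u$ vanishes on at least half of $B_{2\rho}(x)$. We iterate Lemma \ref{L:growth} for $W$ over this range of radii. If $\ve$ is small enough, this gives $\sup_{B_{r_{i+1}}}u\le\frac\theta{16}\sup_{\B_{r_i}}W$. By \eqref{vertical} and the decay of $Z^-$ we deduce
\[
P_{i+1}\le\theta P_i+C\theta^i.
\]

Let $k$ be the number of indices $i<m$ of the first kind. The quantity $\theta^{-i}P_i$ is multiplied by at most $16/\theta$ at these indices, and increases by at most $C$ at the others. Therefore
\[
P_m\le C(1+m)(16/\theta)^k\theta^m.
\]
Fix $\sigma>0$ with $(16/\theta)^\sigma=\theta^{-1/2}$. If $k\le\sigma m$, then $P_m\le C(1+m)\theta^{m/2}$. Otherwise \eqref{first} gives $\sup_{\B_{r_m}}|Z|\le C(\theta_\ve^{\sigma m}+\theta^m)$. This proves \eqref{alt}.

\medskip\noindent\emph{Step 3: H\"older continuity of $Z$.} Suppose that the second case in \eqref{alt} occurs. Let $U_1$ solve $L_aU_1=y^af$ in $\B_r^+$, with Dirichlet data $\min\{U^+,\sup_{B_r}u\}$ on the whole boundary. Its trace on $B_r$ is $u$, and the maximum principle gives
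\[
0\le U_1\le\sup_{B_r}u+Cr^2\le Cr^{2s+\beta}.
\]
The function $U_0=U-U_1$ solves (D) with zero right-hand side, and $|U_0|\le Cr^{2s}$ by \eqref{bounded} and \eqref{vertical}. Hence $Z_0=-y^a\p_yU_0$ solves (N) for $L_{-a}$. By \eqref{sub} we have $|Z_0|\le C$ in $\B_{r/2}$, and \eqref{osc} applies to $Z_0$ there.

It follows that $U_1$ satisfies \eqref{weak} in $\B_{r/2}^+$ with a universally bounded boundary datum. Testing with $\zeta^2U_1$ we find
\[
\int_{\B_{r/4}^+}|Z-Z_0|^2y^{-a}\le\int_{\B_{r/4}^+}|\nabla U_1|^2y^a\le Cr^{Q+2s+\beta}.
\]
By the Cauchy--Schwarz inequality, $\int_{\B_{r/4}}|Z-Z_0|\,dX\le Cr^{Q+1+\beta/2}$. In the first case of \eqref{alt} the same bound holds with $Z_0=0$.

Now let $X=(x_0,y_0)\in\B_{5/8}$, with $y_0\ge0$, and let $\rho\le r/8$. If $y_0\ge r/8$, then $L_{-a}Z=0$ in $\B_{r/8}(X)$ and \eqref{osc} applies to $Z$. Otherwise $\B_\rho(X)\subset\B_{r/4}(x_0)$. In either case
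\[
\inf_{\ell\in\R}\ \rho^{-Q-1}\int_{\B_\rho(X)}|Z-\ell|\le C(\rho/r)^{\alpha_0}+C(r/\rho)^{Q+1}r^{\beta/2}.
\]
For small $\rho$ we choose $r=\rho^{1-\gamma}$, with $\gamma>0$ small and universal. The right-hand side is then at most $C\rho^\alpha$, and Campanato's criterion gives the estimate for $Z$.

\medskip\noindent\emph{Step 4: H\"older continuity of $U$.} For $h\le1/4$ let $u_h=(1+a)h^{-1-a}\int_0^hU(\cdot,y)y^ady$. By \eqref{bounded}, \eqref{vertical} and the identity $Z_y=-y^a(LU+f)$, in $B_{3/4}$ we have $|u-u_h|\le Ch^{2s}$ and $|Lu_h|\le Ch^{2s-2}$. Consequently, for $x,x'\in B_{1/2}$,
\[
|u(x)-u(x')|\le Ch^{2s}+Ch^{2s-2}d(x,x')^{\alpha_0}.
\]
We take $h=d(x,x')^{\alpha_0/2}/4$. This gives the estimate for $u$, and that for $U$ follows from \eqref{vertical}.
\end{proof}

\section{Three-ball and doubling inequalities}\label{S:three}

From now on $\psi=0$ and $b$ is measurable. By Theorem \ref{T:holder} and the approximation \eqref{approx}, the functions $u,\mu$ are continuous and nonnegative, $u\mu=0$, and \eqref{weak} holds with $f=0$. In particular, $|U|$ is a subsolution. After rescaling, Theorem \ref{T:holder} gives
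\begin{equation}\label{scaled}
\sup_{B_{r/2}(x)}(u+r^{2s}\mu)+r^\alpha[u+r^{2s}\mu]_{C^\alpha(B_{r/2}(x))}\le CM(x,r).
\end{equation}
We measure the Cauchy data by
\[
D(x,r)=\frac1{|B_r|}\int_{B_r(x)}(u+r^{2s}\mu),
\]
and we omit the centre in $M$ and $D$ when it is the origin. We first bound $D$ by the right-hand side of \eqref{three}, and then bound $M$ in terms of $D$.

\begin{lemma}\label{L:test}
For each integer $j\ge1$ there exist solutions $\Phi_j$ of {\rm(N)} and $\Theta_j$ of {\rm(D)}, with $f=0$, in $\{y\ge0\}\setminus\{0\}$, such that
\begin{align}
|\Phi_j(X)|&\le C^j|X|^{2s-Q-2j},&\Phi_j(x,0)&\ge C^{-j}|x|^{2s-Q-2j},\label{Phi}\\
|\Theta_j(X)|&\le C^j|X|^{-Q-2j},&\p_y^a\Theta_j(x,0)&\ge C^{-j}|x|^{-2s-Q-2j}.\label{Theta}
\end{align}
Here $\p_y^a\Theta_j$ is understood in the weak sense: $\int_{y>0}\langle A\nabla\Theta_j,\nabla\vf\rangle y^a=-\int_{\G}\vf\,\p_y^a\Theta_j$ whenever $\vf$ has compact support away from the origin.
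\end{lemma}

\begin{proof}
The functions
\[
k_N=\frac{(-\p_t)^j}{(j!)^2}\big(t^{s-1}e^{-y^2/4t}\big),\qquad
k_D=\frac{(-\p_t)^j}{(j!)^2}\big(y^{2s}t^{-1-s}e^{-y^2/4t}\big)
\]
solve $k_t=k_{yy}+\frac ayk_y$ for $y,t>0$. With the notation $(\gamma)_j=\gamma(\gamma+1)\cdots(\gamma+j-1)$, at $y=0$ we have
\begin{equation}\label{kdata}
k_N=\frac{(1-s)_j}{(j!)^2}\,t^{s-1-j},\qquad\p_y^ak_N=0=k_D,\qquad\p_y^ak_D=2s\frac{(1+s)_j}{(j!)^2}\,t^{-1-s-j}.
\end{equation}
On the complex disc $|\tau-t|\le t/2$ one has $\operatorname{Re}(1/\tau)\ge2/(3t)$. Cauchy's estimate therefore gives
\begin{equation}\label{kbound}
|k_N|\le\frac{C^j}{j!}\,t^{s-1-j}e^{-y^2/6t},\qquad|k_D|\le\frac{C^j}{j!}\,y^{2s}t^{-1-s-j}e^{-y^2/6t}.
\end{equation}
We define
\[
\Phi_j(x,y)=\int_0^\infty p(x,t)k_N(y,t)\,dt,\qquad\Theta_j(x,y)=\int_0^\infty p(x,t)k_D(y,t)\,dt.
\]

Let $k$ be either kernel, and put $H=pk$. Since $p_t=-Lp$, for every test function $\vf$ we have
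\begin{equation}\label{parab}
\frac d{dt}\int_{y>0}H\vf\,y^a+\int_{y>0}\langle A\nabla H,\nabla\vf\rangle y^a=-\p_y^ak(0,t)\int_{\G}p\,\vf.
\end{equation}
Set $m=Q/2+j-s$ if $k=k_N$, and $m=Q/2+j+s$ if $k=k_D$. In both cases $m>0$. On compact sets not containing the origin, \eqref{gauss} and \eqref{kbound} show that $H=O(t^{-1-m}e^{-\ve/t})$ for some $\ve>0$. The boundary term in \eqref{parab} vanishes when we test with $\zeta^2H$. Hence, on such sets, the parabolic Caccioppoli inequality gives
\[
\int_T^{2T}\|\nabla H\|_{L^2(y^a)}\,dt=O\big((1+T)T^{-1-m}e^{-\ve/2T}\big),
\]
which is summable over dyadic $T$. Thus $\Phi_j$ and $\Theta_j$ are in $W^{1,2}_{loc}(y^a)$ away from the origin. Integrating \eqref{parab} over $(0,\infty)$ we obtain the stated equations, with
\[
\p_y^a\Theta_j(x,0)=\int_0^\infty p(x,t)\,\p_y^ak_D(0,t)\,dt.
\]

Finally, $\int_0^\infty t^{-1-m}e^{-z/t}dt=\Gamma(m)z^{-m}$, and the numbers $\Gamma(m)/j!$ and $(1\pm s)_j/j!$ lie between $C^{-j}$ and $C^j$. The upper bounds in \eqref{Phi} and \eqref{Theta} now follow from \eqref{gauss} and \eqref{kbound}, and the lower bounds from \eqref{gauss} and \eqref{kdata}.
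\end{proof}

\begin{lemma}\label{L:data}
Let $U$ be a bounded solution in $\B_R^+$, and let $0<r\le\rho\le R/4$. Then, for every integer $j\ge1$,
\[
D(\rho)\le C^j\big[(\rho/r)^{2j+2}M(r)+(\rho/R)^{2j}M(R)\big].
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be the piecewise linear function of $|X|$ which equals one on $[r/2,R/4]$ and vanishes outside $[r/4,R/2]$. We test the equation for $U$ with $\zeta\Phi_j$ and that for $\Phi_j$ with $\zeta U$, and subtract. We do the same with $\Theta_j$. This gives
\begin{align*}
\int_{\G}\zeta\,\Phi_j\,\mu&=\int_{y>0}\langle A\nabla\zeta,\Phi_j\nabla U-U\nabla\Phi_j\rangle y^a,\\
\int_{\G}\zeta\,u\,\p_y^a\Theta_j&=\int_{y>0}\langle A\nabla\zeta,\Theta_j\nabla U-U\nabla\Theta_j\rangle y^a.
\end{align*}
The gradient of $\zeta$ is supported in the annuli $t/4\le|X|\le t/2$, where $t=r$ or $t=R$. By the Caccioppoli inequality, each of them contributes to the first identity at most
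\[
Ct^{Q-2s}M(t)\sup_{|X|\ge t/8}|\Phi_j|\le C^jt^{-2j}M(t),
\]
and to the second at most $C^jt^{-2j-2s}M(t)$. The integrands on the left are nonnegative. From the lower bounds in Lemma \ref{L:test} we thus obtain
\begin{align*}
\rho^{2s-Q}\int_{B_\rho\setminus B_{r/2}}\mu&\le C^j\big[(\rho/r)^{2j}M(r)+(\rho/R)^{2j}M(R)\big],\\
\rho^{-Q}\int_{B_\rho\setminus B_{r/2}}u&\le C^j\big[(\rho/r)^{2j+2s}M(r)+(\rho/R)^{2j+2s}M(R)\big].
\end{align*}
On $B_{r/2}$ we have $u+\rho^{2s}\mu\le C(\rho/r)^{2s}M(r)$ by \eqref{scaled}. The lemma follows.
\end{proof}

We next show that smallness of the Cauchy data propagates to the thick space. Carleman estimates are not available. We use instead the classical device of passing to imaginary values of $y$, for which the equation is hyperbolic.

\begin{lemma}\label{L:cauchy}
There exist universal $c_1,\kappa\in(0,1)$ such that every bounded solution in $\B_\rho^+$ satisfies
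\[
M(c_1\rho)\le CD(\rho)^\kappa M(\rho)^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction to the Neumann problem.} We assume $\rho=2$ and $M(2)=1$. By \eqref{scaled}, the norms of $u$ and $\mu$ in $L^2(B_1)$ are at most $CD(2)^{1/2}$. Let $V$ satisfy \eqref{weak} with $f=0$ and the same $\mu$, and vanish on the curved part of $\p\B_1^+$. Then $\|V\|_{W^{1,2}(y^a)}\le CD(2)^{1/2}$, and $W=U-V$ solves (N).

Since \eqref{sub} applies to $|U|$, it suffices to prove the following. If $W$ solves (N) with $f=0$, and $0<\ve\le1$, then
\begin{equation}\label{claim}
\|W\|_{L^2(\B_1^+,y^a)}\le1,\quad\|w\|_{L^2(B_{1/2})}\le\ve\quad\Longrightarrow\quad\|W\|_{L^2(\B_c^+,y^a)}\le C\ve^c.
\end{equation}
By \eqref{approx} we may assume that $b$ is smooth.

\medskip\noindent\emph{Step 2: Analyticity in $y$.} Set $W_0=W$ and $W_{k+1}=y^{-a}\p_y(y^a\p_yW_k)$. Applying Lemma \ref{L:conj} twice, we see inductively that $W_{k+1}=LW_k$ and that $W_{k+1}$ solves (N). Two applications of the Caccioppoli inequality give
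\[
\|W_{k+1}\|_{L^2(\B_{r-h}^+,y^a)}\le Ch^{-2}\|W_k\|_{L^2(\B_r^+,y^a)}.
\]
Iterating $k$ times with $h=1/(4k)$, and using \eqref{sub}, we find $\sup_{\B_{2/3}}|W_k|\le C^{k+1}(k!)^2$. We apply the Caccioppoli inequality to $LW_k=W_{k+1}$ on horizontal slices and let $y\to0$. This yields $Lw_k=w_{k+1}$ in $B_{1/2}$ and $\|w_k\|_{W^{1,2}(B_{1/2})}\le C^{k+1}(k!)^2$. We also have
\[
W_k(x,y)=w_k(x)+\int_0^yt^{-a}\int_0^t\tau^aW_{k+1}(x,\tau)\,d\tau\,dt.
\]
Iterating this identity we obtain, for $x\in B_{1/2}$ and small $y$,
\begin{equation}\label{series}
W(x,y)=\sum_{k\ge0}\gamma_kw_k(x)y^{2k},\qquad\gamma_k=\prod_{i=1}^k\frac1{2i(2i-1+a)}\le\frac{C^k}{(k!)^2}.
\end{equation}
The series defines a holomorphic map $z\mapsto W(\cdot,z)\in W^{1,2}(B_{1/2})$, universally bounded in a disc $|z|<2c_2$. We take $c_2\le\sqrt\lambda/16$.

\medskip\noindent\emph{Step 3: The energy estimate.} The function $h(x,t)=W(x,it)$ is real, even in $t$, and solves $h_{tt}+\frac ath_t+Lh=0$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1/8]$ and $\chi=0$ on $[1/4,\infty)$. For $0<t\le c_2$ set
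\[
E(t)=\int_{\G}\chi\big(|x|+\lambda^{-1/2}t\big)\,e\,dx,\qquad e=h_t^2+\langle b\nabla_xh,\nabla_xh\rangle.
\]
Since $|2h_t\langle b\nabla_xh,\nabla_x|x|\rangle|\le\lambda^{-1/2}e$ and $\chi'\le0$, the equation gives
\[
E'=-\frac{2a}t\int\chi h_t^2+\int\chi'\big(\lambda^{-1/2}e-2h_t\langle b\nabla_xh,\nabla_x|x|\rangle\big)\le\frac{2|a|}tE.
\]
Thus $t^{-2|a|}E(t)$ is nonincreasing. On the other hand,
\[
\int_{B_{1/4}}|\nabla_xw|^2\le C\int_{B_{1/2}}(w^2+|w||w_1|)\le C\ve,
\]
so that \eqref{series} gives $E(t)\le C(\ve+t^2)$. We use the latter bound for $t\le\sqrt\ve$ and the monotonicity for $t\ge\sqrt\ve$. This gives $E(t)\le C\ve^{1-|a|}$ for all $t\le c_2$. Integrating $h_t$, we conclude that
\[
\|W(\cdot,it)\|_{L^2(B_{1/16})}\le C\ve^{(1-|a|)/2},\qquad|t|\le c_2.
\]
The function $\log\|W(\cdot,z)\|_{L^2(B_{1/16})}$ is subharmonic and universally bounded above. By the two-constants theorem in the half-disc $\{|z|<c_2,\ \operatorname{Re}z>0\}$, we get $\|W(\cdot,y)\|_{L^2(B_{1/16})}\le C\ve^c$ for $0\le y\le c_2/2$. This proves \eqref{claim}.
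\end{proof}

\begin{proof}[Proof of Theorem \ref{T:three}]
We translate $x$ to the origin, fix $r,R,j$, and assume $M(R)>0$. Let $G(\rho)$ be the bracket in \eqref{three}, and let $S=\sup_{r\le\rho\le R}M(\rho)/G(\rho)$, which is finite. If $\rho\ge c_1R/4$, then $M(\rho)\le M(R)\le C^jG(\rho)$. Otherwise, Lemmas \ref{L:cauchy} and \ref{L:data} give
\[
M(\rho)\le C\big(C^jG(\rho/c_1)\big)^\kappa\big(SG(\rho/c_1)\big)^{1-\kappa}\le C^jS^{1-\kappa}G(\rho).
\]
Hence $S\le C^j(1+S^{1-\kappa})$, and so $S\le C_0^j$. This is \eqref{three}.

We fix from now on $c_0=\min\{c_1,1/(2C_0)\}$. Suppose that $M(x,r)=O(r^k)$ for every $k$. In \eqref{three} we take $R=1-|x|$ and $\rho=c_0R$, and we let first $r\to0$ and then $j\to\infty$. We find that $U=0$ in $\B_{c_0(1-|x|)}(x)$. The set of points of infinite order is therefore both open and closed in $B_1$. If it is not empty, then $u=\mu=0$ in $B_1$.
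\end{proof}

For a nontrivial solution we can now define the \emph{doubling index}
\[
N(x,r)=\log_2\frac{M(x,r)}{M(x,c_0r)}.
\]
Lemma \ref{L:cauchy} gives
\begin{equation}\label{lower}
D(x,r)\ge c\,2^{-N(x,r)/\kappa}M(x,r).
\end{equation}
In particular, $u+\mu$ does not vanish identically in any ball, and $\mathcal N<\infty$. In the next statement it is essential that the dependence on $N(x,R)$ is linear.

\begin{corollary}\label{C:doubling}
Let $U$ be a bounded nontrivial solution in $\B_1^+$. Then
\begin{equation}\label{mono}
N(x,\rho)\le C\big(1+N(x,R)\big)\qquad\text{for }0<\rho\le R\le1-|x|,
\end{equation}
and
\begin{equation}\label{global}
N(x,r)\le C\mathcal N\qquad\text{for }x\in B_{3/4},\ 0<r\le1/4.
\end{equation}
\end{corollary}

\begin{proof}
We omit the centre. Let $N\ge1$ be an integer with $N(R)\le N$. We apply \eqref{three} with $j=N$ and $\rho=c_0R$. The last term is at most $(2C_0c_0^2)^NM(c_0R)\le\frac12M(c_0R)$, and can be absorbed. We obtain
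\begin{equation}\label{poly}
M(R)\le2^NM(c_0R)\le(R/r)^{5N}M(r),\qquad r\le c_0R.
\end{equation}
With $r=c_0^2R$, this proves \eqref{mono} for $\rho\ge c_0R$. For $\rho\le c_0R$ we apply \eqref{three} with $j=5N$ and $r=c_0\rho$. By \eqref{poly}, the last term is at most $(C_0\rho/R)^jM(\rho)\le\frac12M(\rho)$. Hence $M(\rho)\le C^NM(c_0\rho)$, and \eqref{mono} follows.

To prove \eqref{global} we normalise $\sup|U|=1$. By \eqref{scaled}, $M(x_1,c_0/4)\ge2^{-C\mathcal N}$ at some $x_1\in B_{1/2}$. Suppose that $x\in B_{3/4}$ and $M(x,c_0/4)\ge2^{-N}$. Then $N(x,1/4)\le N$, and \eqref{poly} gives
\[
M(x',c_0/4)\ge M(x,c_0/8)\ge2^{-CN}\qquad\text{if }d(x,x')\le c_0/8.
\]
Every point of $B_{3/4}$ is reached from $x_1$ in a universally bounded number of such steps. Thus $N(x,1/4)\le C\mathcal N$ in $B_{3/4}$, and we conclude by \eqref{mono}.
\end{proof}

\section{Dimension of the free boundary}\label{S:dim}

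The estimates \eqref{scaled}, \eqref{lower} and \eqref{global} already show that $\Gamma^\star(U)$ is porous, but with a constant depending on $U$. To obtain a universal exponent we show that a large doubling index cannot persist throughout a ball. This way of using the doubling index goes back to Logunov and Malinnikova, see \cite{Lo,LM}. When $B_{2r}(x)\Subset B_1$ we set
\[
N^*(x,r)=\sup\{N(x',t)\mid x'\in B_r(x),\ 0<t\le r\},
\]
which is finite by \eqref{mono}.

\begin{lemma}\label{L:halve}
There exist universal $N_0,K\ge1$ such that, with $h=r/K$, the ball $B_r(x)$ contains a ball $B_h(z)$ with the following property:
\begin{itemize}
\item[(a)] if $N^*(x,r)\ge2N_0$, then $N^*(z,h)\le\frac12N^*(x,r)$;
\item[(b)] if $N^*(x,r)<2N_0$, then $B_h(z)\cap\Gamma^\star(U)=\varnothing$.
\end{itemize}
\end{lemma}

\begin{proof}
After rescaling we have $x=0$, $r=1$ and $M(0,1)=1$. Put $N=N^*(0,1)$.

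(a) Suppose, to the contrary, that $N^*(z,h)>N/2$ for all $z\in B_{1/4}$. Set $g=u+h^{2s}\mu$. Given $z\in B_{1/4}$, there exist $z'\in B_h(z)$ and $t'\le h$ with $N(z',t')>N/2$. If $N_0$ is large, \eqref{mono} implies that $N(z',t)\ge c_3N$ for all $t\in[h,1]$, with $c_3>0$ universal.

Fix an integer $m$ with $c_3m\ge2+1/\kappa$, and let $t=2c_0^{-m}h$. For large $K$ we have $t\le1$. By \eqref{scaled},
\[
M(z',t)\ge2^{c_3mN}M(z',2h)\ge c\,2^{c_3mN}g(z).
\]
By \eqref{lower}, the mean of $g$ on $B_t(z')$ is therefore at least
\[
(h/t)^{2s}D(z',t)\ge c\,2^{(c_3m-1/\kappa)N}g(z)\ge2^Ng(z),
\]
provided that $N_0$ is large. This fixes $N_0$, independently of $K$. With $T=1+2c_0^{-m}$, we have shown that within distance $Th$ of each $z\in B_{1/4}$ there is a point where $g\ge2^Ng(z)$.

Since $N(0,t)\le N$ for $t\le1$, \eqref{lower} provides $z_0\in B_h$ with $g(z_0)\ge D(0,h)\ge K^{-CN}$. Starting from $z_0$, we can repeat the above step $\lfloor K/(8T)\rfloor$ times without leaving $B_{1/4}$. As $g\le C$ there by \eqref{scaled}, we obtain
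\[
\big(2^{\lfloor K/(8T)\rfloor}K^{-C}\big)^N\le C.
\]
This is false for all sufficiently large $K$.

(b) In this case \eqref{lower} gives $D(0,1/4)\ge c$. Thus $u+\mu\ge c$ at some $z\in B_{1/4}$. By \eqref{scaled} we have $u+\mu>0$ in $B_h(z)$ if $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $F=\Gamma^\star(U)\cap B_{1/2}$. For $r\le1/8$ define
\[
\omega(x,r)=\begin{cases}\max\{N^*(x,r),N_0\}&\text{if }B_r(x)\cap F\ne\varnothing,\\0&\text{otherwise},\end{cases}
\qquad I(r)=\int_{\G}\omega(x,r)\,dx.
\]
The function $\omega(\cdot,r)$ is lower semicontinuous, and $\omega(x',r')\le\omega(x,r)$ whenever $r'\le r$ and $B_{r'}(x')\subset B_r(x)$. By \eqref{global}, $I(1/8)\le C\mathcal N$.

Let $r\le1/16$, suppose that $\omega(x,r)>0$, and let $B_h(z)$ be given by Lemma \ref{L:halve}. For every $x'\in B_{h/2}(z)$ we have
\[
\omega(x',h/2)\le\omega(z,h)\le\tfrac12\omega(x,r),\qquad\omega(x',2r)\ge\omega(x,r).
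\]
It follows that
\[
\int_{B_r(x)}\big[\omega(x',2r)-\omega(x',h/2)\big]dx'\ge\tfrac12|B_{h/2}|\,\omega(x,r).
\]
Since the integrand is nonnegative, this also holds when $\omega(x,r)=0$. Integrating in $x$ we find
\[
I(2r)-I(h/2)\ge\tfrac12(2K)^{-Q}I(r)\ge\tfrac12(2K)^{-Q}I(h/2).
\]
Thus $I$ decreases by a universal factor each time the radius is divided by $4K$. We conclude that $I(r)\le C\mathcal Nr^\delta$ for a universal $\delta>0$. Since $\omega(\cdot,r)\ge1$ on the $r$-neighbourhood of $F$, this proves \eqref{mink}.

In particular, $F$ has dimension at most $Q-\delta$. By \eqref{lower}, $U$ is nontrivial in every smaller ball. The same bound therefore holds near each point of $B_1$.
\end{proof}

This also completes the proof of Theorem \ref{T:carnot}. In the remainder of the paper $\G=\R^n$.

\begin{proof}[Proof of Theorem \ref{T:sharp}(i)]
Fix $d>n-1$.

\medskip\noindent\emph{Step 1:} If $b$ is constant and $U$ is nontrivial, then $\mathcal H^d(\Gamma^\star(U))=0$. Indeed, by a linear change of variables we may take $b=\mathbb I$. In this case $\Gamma(U)$ has locally finite $(n-1)$-dimensional Minkowski content for every $a\in(-1,1)$, by \cite{FS}. The rest of $\Gamma^\star(U)$ is the zero set of $\mu$ in the interior of $\{u=0\}$. Near such points $Z$ solves (N) for $L_{-a}$, and so do all its tangential derivatives. Iterating \eqref{sub}, we see that $\mu$ is real analytic there. By \eqref{lower} it does not vanish identically in any ball, so its zero set has dimension at most $n-1$.

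\medskip\noindent\emph{Step 2:} Let $b\in\mathrm{VMO}$ and $F=\Gamma^\star(U)\cap B_{1/2}$. We claim that there is $\tau>0$ with the following property. For all $x\in F$ and $r\le\tau$, the set $F\cap B_r(x)$ is covered by finitely many balls centred on $F$, with radii $\rho_i\ge\tau r$ such that $\sum\rho_i^d\le r^d/2$.

If not, for each $\tau=1/k$ we have a pair $(x_k,r_k)$ for which this fails. Set
\[
U_k(X)=\frac{U(x_k+r_kX)}{M(x_k,r_k)}.
\]
By \eqref{global}, on each fixed ball the $U_k$ are uniformly bounded for large $k$. By \eqref{sub} and Theorem \ref{T:holder}, along a subsequence $U_k\to U_\infty$ locally uniformly and weakly in $W^{1,2}_{loc}(y^a)$, and $\mu_k\to\mu_\infty$ locally uniformly. Since $b\in\mathrm{VMO}$, we may also assume that $b(x_k+r_k\,\cdot)$ converges a.e. to a constant matrix. Passing to the limit in \eqref{weak}, we see that $U_\infty$ solves a constant coefficient problem. By \eqref{global} it does not vanish identically near the origin, so it is nontrivial by Lemma \ref{L:cauchy}.

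By Step 1, the compact set $\Gamma^\star(U_\infty)\cap\overline{B_1}$ is covered by finitely many open balls with $\sum(2\rho_i)^d\le1/2$. For large $k$ they also cover $\Gamma^\star(U_k)\cap\overline{B_1}$. We scale back, discard the balls which miss $F$, and recentre the others on $F$ after doubling their radii. This contradicts the choice of $(x_k,r_k)$ and proves the claim.

\medskip\noindent\emph{Step 3:} Given $\rho<\tau$, we start from a finite cover of $F$ by balls of radius $\tau$ centred on $F$. We apply Step 2 repeatedly to every ball of radius larger than $\rho$. The sum of the $d$-th powers of the radii never increases, and the process ends with all radii in $[\tau\rho,\rho]$. Hence $F$ is covered by $O(\rho^{-d})$ balls of radius $\rho$. As $d>n-1$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:nonlocal}]
By \cite{ST,CSt}, $v$ has an extension $U$ of finite weighted energy with $L_aU=0$ for $y>0$ and $-\p_y^aU=c_sL^sv$, where $c_s>0$. Thus $U$ solves \eqref{P} near each point of $\Omega$, and Theorem \ref{T:holder} gives the first assertion.

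With $\gamma_k$ as in \eqref{series}, set $\Psi=\sum_k\gamma_ky^{2k}L^k\psi$. By the assumption on $\psi$ and the Caccioppoli inequality, near each point of $\Omega$ this series converges uniformly and in $W^{1,2}(y^a)$. Its sum solves (N) with $f=0$ and has trace $\psi$. Therefore $U-\Psi$ solves the problem with zero obstacle, and it is nontrivial near every point of $\Omega\cap\p\{v>\psi\}$. We conclude by Theorems \ref{T:main} and \ref{T:sharp}(i).
\end{proof}

\section{A fractal free boundary}\label{S:example}

As David and Mayboroda do for Green functions in \cite{DM}, we construct the solution first and read off the coefficients afterwards.

\begin{proof}[Proof of Theorem \ref{T:sharp}(ii)]
Identify $\R^2$ with $\mathbb C$, fix $0<q<1/\sqrt2$, and set
\[
\mathcal R=[-\sqrt2,\sqrt2]\times[-1,1],\qquad S_\pm(z)=\pm\tfrac1{\sqrt2}+iqz.
\]
The rectangles $\mathcal R_\pm=S_\pm(\mathcal R)$ are disjoint and lie in the interior of $\mathcal R$. The self-similar Cantor set $E$ generated by $S_\pm$ has dimension $\log2/\log(1/q)$, which tends to $2$ as $q\to1/\sqrt2$. We shall find a Lipschitz function $u\ge0$ vanishing exactly on $E$, and a symmetric uniformly elliptic $b$, such that $\dv(b\nabla u)=1$ in the interior of $\mathcal R$.

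\medskip\noindent\emph{Step 1: The building block.} Let $\Omega=\mathcal R\setminus(\mathcal R_+\cup\mathcal R_-)$. The part $P$ of $\overline\Omega$ in the closed first quadrant is a simple polygon. Its boundary consists of two arcs lying on the axes, an arc $\ell_1\subset\p\mathcal R$ from $\sqrt2$ to $i$, and an arc $\ell_0\subset\p\mathcal R_+$ from $\frac1{\sqrt2}+q$ to $\frac1{\sqrt2}-q$. We parametrise $\ell_0,\ell_1$ on $[0,1]$ with constant speed. Then, up to complex conjugation,
\begin{equation}\label{tent}
S_+^{-1}(\ell_0(\sigma))=\ell_1(|1-2\sigma|).
\end{equation}
By the piecewise linear Schoenflies theorem there is a piecewise affine homeomorphism $F:[0,1]^2\to P$ with $F(\sigma,0)=\ell_0(\sigma)$ and $F(\sigma,1)=\ell_1(\sigma)$. Put $J=|\det DF|$, and define $g$ on $[0,1]^2$ by
\begin{equation}\label{fixed}
g(\sigma,\tau)=g(\sigma,0)+\int_0^\tau J(\sigma,t)\,dt,\qquad g(\sigma,0)=2q^2g(|1-2\sigma|,1).
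\end{equation}
Since $2q^2<1$, this is a fixed point equation for $g(\cdot,0)$ under a contraction of $L^\infty(0,1)$. Its solution is bounded above and below by positive constants.

On $P$ we define a function $u$ and a vector field $Y$ by
\[
u\circ F=q^2+(1-q^2)\tau,\qquad Y\circ F=\frac gJ\,\p_\tau F.
\]
Both $Y$ and $\nabla u$ are bounded, and $\langle Y,\nabla u\rangle\circ F=(1-q^2)g/J$. Hence there is $c_q>0$ such that, almost everywhere,
\begin{equation}\label{angle}
\langle Y,\nabla u\rangle\ge c_q(|Y|^2+|\nabla u|^2)>0.
\end{equation}
For smooth $\vf$, a change of variables gives
\[
\int_P\big(\langle Y,\nabla\vf\rangle+\vf\big)=\iint\p_\tau(g\,\vf\circ F)\,d\sigma\,d\tau=\int_0^1\big[g(\sigma,1)\vf(\ell_1(\sigma))-g(\sigma,0)\vf(\ell_0(\sigma))\big]d\sigma.
\]
We extend $u$ and $Y$ to $\Omega$ by reflection in the axes. Let $\nu$ be the measure on $\p\mathcal R$ obtained by reflecting the image of $g(\sigma,1)d\sigma$ under $\ell_1$. By \eqref{tent} and \eqref{fixed},
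\begin{equation}\label{flux}
\int_\Omega\big(\langle Y,\nabla\vf\rangle+\vf\big)=\int\vf\,d\nu-q^2\sum_\pm\int\vf\circ S_\pm\,d\nu.
\end{equation}

\medskip\noindent\emph{Step 2: Self-similar extension.} If $S$ is a composition of $m$ of the maps $S_\pm$, we define $u$ and $Y$ on $S(\Omega)$ by $u\circ S=q^{2m}u$ and $Y\circ S=(DS)Y$. We set $u=0$ on $E$. The values of $u$ match on the boundaries of the rectangles, so $u$ is Lipschitz and $\{u=0\}=E$. Since $(\nabla u)\circ S=(DS)\nabla u$ and $|E|=0$, \eqref{angle} holds a.e. in $\mathcal R$. Moreover,
\[
\int_{S(\Omega)}\big(\langle Y,\nabla\vf\rangle+\vf\big)=q^{2m}\int_\Omega\big(\langle Y,\nabla(\vf\circ S)\rangle+\vf\circ S\big).
\]
Let $\vf$ vanish on $\p\mathcal R$. We apply \eqref{flux} to $\vf\circ S$ and sum over all compositions of length less than $m$. The boundary terms telescope, leaving a remainder $O((2q^2)^m)$. Letting $m\to\infty$ we obtain $\dv Y=1$.

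\medskip\noindent\emph{Step 3: The coefficients.} Define
\[
b=\mathbb I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}+\frac{Y\otimes Y}{\langle Y,\nabla u\rangle}.
\]
This matrix is symmetric and nonnegative, and $b\nabla u=Y$. By \eqref{angle},
\[
\operatorname{tr}b\le1+c_q^{-1},\qquad\det b=\frac{\langle Y,\nabla u\rangle}{|\nabla u|^2}\ge c_q,
\]
so $b$ is uniformly elliptic. If $n>2$ we complete it with the identity in the remaining variables. The function
\[
U(x,y)=u(x_1,x_2)-\frac{y^2}{2(1+a)}
\]
satisfies $L_aU=0$, $U(\cdot,0)\ge0$ and $\p_y^aU=0$. It therefore solves the thin obstacle problem with zero obstacle, and its free boundary is $E\times\R^{n-2}$. We centre at a point of this set, rescale, and take $q$ close to $1/\sqrt2$.
\end{proof}

\end{document}
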